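# State evolution for vector approximate message passing at all iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rangan, Schniter and Fletcher proved that vector approximate message passing (VAMP) follows its state evolution for a fixed number of iterations as the dimension $N$ tends to infinity. Later work reached order $\log N/\log\log N$ iterations. We prove that, under an explicit stability condition, state evolution holds for all iterations simultaneously, with error $O(\log N/\sqrt N)$. We also prove that VAMP then converges geometrically to an exact fixed point at finite $N$. No convexity or high-temperature assumption is used, and the stability threshold is sharp. For Bayes-optimal VAMP with precomputed precisions, the condition holds at almost every noise level. For the original algorithm it can fail, even when the matched state evolution has a unique fixed point.

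## 1. Previous results and what is new

Theorem 1 of Rangan, Schniter and Fletcher [1] establishes state evolution (SE) for VAMP with a right-orthogonally invariant matrix, at each fixed iteration. Takeuchi [2] proved a complex version. There are extensions to other algorithms, matrices and denoisers [3–7], all with a fixed number of iterations.

The longest horizon I know for VAMP is that of Cademartori and Rush [8], who reach order $\log N/\log\log N$ iterations. They ask whether the method of Li and Wei, which reaches $N/\mathrm{polylog}\,N$ iterations in spiked Gaussian models, extends to their setting.

More is known for Gaussian matrices. Reeves [9] treats general first-order methods for $o(\log N)$ iterations. Li and Wei [10] and Li, Fan and Wei [11] reach polynomially many iterations in particular models. Celentano, Fan and Mei [12] prove finite-$N$ convergence of AMP for $\mathbb Z_2$-synchronization at large signal strength.

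Convergence of VAMP is known for sufficiently strongly convex penalties [13], and in the Bayes-optimal case when $N\to\infty$ is taken first [14]. Takahashi and Kabashima [15] derived the microscopic stability condition, $\chi<1$ below, by a non-rigorous linearization.

This paper proves the following.

- **Theorem 1** extends the horizon to order $\log N$ under the Lipschitz hypotheses of [1], without a stability assumption.
- **Theorem 2**, the main result, removes the horizon altogether when the SE fixed point is stable, and proves finite-$N$ convergence.
- **Proposition 3** shows that the stability threshold cannot be relaxed.
- **Theorem 4** evaluates the stability condition in the Bayes-optimal case.

We use the conditioning method of [17, 1] in the sequential form of [18]. As in [10], we control the span of the Gaussian innovations uniformly. The main new ingredient is a norm in which VAMP contracts on all inputs reachable by a short adaptive sequence of matrix–vector products. Applying it to $N+1$ separate sequences bounds the full Jacobian.

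## 2. Setting and results

For $a,b\in\mathbb R^N$ write $\langle a\rangle=N^{-1}\sum_i a_i$, $\langle a,b\rangle=\langle ab\rangle$ and $\|a\|^2=\langle a,a\rangle$. Thus **norms are normalized**. Products and scalar functions act entrywise. On $\mathbb R^N\times\mathbb R$ put $\|(a,\gamma)\|^2=\|a\|^2+\gamma^2$. Constants $c,C$ do not depend on $N$, on the iteration $k$, or on the accuracy $t$.

### The algorithm

Let $y=Ax+U\xi$ with $A=U\,\mathrm{Diag}(s)V^{\mathsf T}$, where $U$ is orthogonal and $V$ is Haar distributed on $O(N)$. Rectangular matrices are covered by zero padding, as in [1]. Everything except $V$ is deterministic. Data independent of $V$, such as Gaussian noise, are handled by conditioning.

Let $g_1(r,\gamma)$ be a scalar denoiser, and let
$$g_2(r,\gamma)=(\gamma_wA^{\mathsf T}A+\gamma I)^{-1}(\gamma_wA^{\mathsf T}y+\gamma r).$$
VAMP visits states $(r_{jk},\gamma_{jk})$ in the order $(j,k)=(2,0),(1,1),(2,1),(1,2),\dots$. We call $j$ the *side* and put $j'=3-j$. From $(r,\gamma)$ on side $j$, VAMP computes $\hat x=g_j(r,\gamma)$ and $\alpha=N^{-1}\mathrm{tr}\,\partial_rg_j(r,\gamma)$, and moves to
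$$\Big(\frac{\hat x-\alpha r}{1-\alpha},\ \gamma\frac{1-\alpha}{\alpha}\Big).$$
This is Algorithm 3 of [1]. A run started at $(1,0)$ reaches $(2,0)$ without using $A$, so starting at $(2,0)$ loses nothing.

Put $p_{1k}=r_{1k}-x$, $p_{2k}=V^{\mathsf T}(r_{2k}-x)$ and $z_{jk}=(p_{jk},\gamma_{jk})$. Put $w_1=x$, $w_2=(s,\xi)$, $V_1=V^{\mathsf T}$, $V_2=V$, and
$$\psi_1(p,x,\gamma)=g_1(x+p,\gamma)-x,\qquad \psi_2(p,(s,\xi),\gamma)=\frac{\gamma_ws\xi+\gamma p}{\gamma_ws^2+\gamma}.$$
A prime on a function denotes the derivative in its first argument. Define the *half-step* $H_j(p,\gamma)=(v,\gamma^+)$ by
$$\alpha=\langle\psi_j'(p,w_j,\gamma)\rangle,\qquad v=\frac{\psi_j(p,w_j,\gamma)-\alpha p}{1-\alpha},\qquad \gamma^+=\gamma\frac{1-\alpha}{\alpha}.$$
The state after $(p,\gamma)$ is then $(V_jv,\gamma^+)$.

### Assumptions and state evolution

**(A1)** The empirical laws of $w_1$ and $w_2$ converge in 2-Wasserstein distance to the laws of $W_1=X$ and $W_2=(S,\Xi)$. Also $\theta^N_{20}:=(\|r_{20}-x\|^2,\gamma_{20})$ converges to some $\theta_{20}$.

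**(A2)** Locally uniformly in $\gamma,\tilde\gamma>0$, both $h=g_1$ and $h=g_1'$ satisfy
$$|h(r,\gamma)-h(\tilde r,\tilde\gamma)|\le C|r-\tilde r|+C(1+|r|)|\gamma-\tilde\gamma|.$$

**(A3)** The function $g_1$ is $C^3$. Its partial derivatives of order at most three grow at most polynomially in $r$, locally uniformly in $\gamma$.

(A1) and (A2) are the convergence and Lipschitz hypotheses of [1].

For $\theta=(\tau,\gamma)$, let $P\sim\mathcal N(0,\tau)$ be independent of $W_j$. Evaluate $\psi_j$ at $(P,W_j,\gamma)$ and set
$$\bar\alpha_j=\mathbb E\psi_j',\qquad f_j=\frac{\psi_j-\bar\alpha_jP}{1-\bar\alpha_j},\qquad \sigma_j^2=\mathbb E(f_j')^2,\qquad \varphi_j(\theta)=\Big(\mathbb Ef_j^2,\ \gamma\frac{1-\bar\alpha_j}{\bar\alpha_j}\Big).$$
Call $\theta$ *admissible* on side $j$ if $\tau,\gamma>0$ and $\bar\alpha_j\in(0,1)$. Stein's lemma gives
$$\mathbb Ef_j^2=\frac{\mathbb E\psi_j^2-\bar\alpha_j^2\tau}{(1-\bar\alpha_j)^2}.\tag{1}$$
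So applying $\varphi_2,\varphi_1,\varphi_2,\dots$ to $\theta_{20}$ produces the state evolution $\theta_{jk}=(\tau_{jk},\bar\gamma_{jk})$ of [1].

A superscript $N$ means that $W_j$ is given the empirical law of $w_j$. This defines $\mathbb E^N$, $\varphi_j^N$, and the *finite-$N$ SE* $\theta^N_{jk}$ started at $\theta^N_{20}$. Since (A1) has no rate, rates must be stated relative to $\theta^N_{jk}$.

Fix test functions $F_j$ that are pseudo-Lipschitz of order two, meaning $|F_j(a)-F_j(b)|\le C(1+|a|+|b|)|a-b|$. Define the observed and predicted statistics
$$O_j(p,\gamma)=\big(\gamma,\langle\psi_j'\rangle,\langle F_j(\psi_j,p,w_j)\rangle\big),\qquad M_j(\theta)=\big(\gamma,\bar\alpha_j,\mathbb EF_j(\psi_j,P,W_j)\big),$$
and the error
$$\mathrm{Err}_{jk}=|O_j(z_{jk})-M_j^N(\theta^N_{jk})|.$$
For example, $F_j=\psi_j^2$ gives the mean squared error of $\hat x_{jk}$.

We also treat *scheduled VAMP*, in which $\gamma_{1k}$ is replaced by the precomputed number $\bar\gamma_{1k}$. The same replacement is made in its finite-$N$ SE. Its limiting SE is unchanged. Theorems 1 and 2 cover both versions.

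**Theorem 1.** Assume (A1) and (A2), and fix compact sets $\mathcal K_j$ of admissible points. There are $c,C>0$ and $\Lambda\ge2$ such that the following holds for large $N$ and $C\log N/\sqrt N\le t\le c$. With probability at least $1-e^{-cNt^2}$,
$$\mathrm{Err}_{jk}\le\Lambda^{k+1}t$$
for all $(j,k)$ such that $\Lambda^{k+1}t\le c$ and the finite-$N$ SE has stayed in $\mathcal K_1,\mathcal K_2$ up to $(j,k)$.

### The main theorem

Suppose now that all $\theta_{jk}$ are admissible and converge, as $k\to\infty$, to admissible points $\theta_j^*=(\tau_j^*,\gamma_j^*)$. Let $\Phi=\varphi_2\circ\varphi_1$. Let $J$ be the $2\times2$ matrix $D\Phi(\theta_1^*)$, with its second row set to zero for scheduled VAMP. Evaluate $\sigma_j$ at $\theta_j^*$, write spr for the spectral radius, and put
$$\chi=\sigma_1^2\sigma_2^2,\qquad \rho_*=\max\Big\{\sqrt\chi,\ \mathrm{spr}(J),\ \limsup_k|\bar\gamma_{1k}-\gamma_1^*|^{1/k}\Big\}.$$
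For ordinary VAMP with $\mathrm{spr}(J)<1$, the third term is at most the second.

**Theorem 2.** In this situation, assume (A1)–(A3) and $\rho_*<1$, and fix $\rho\in(\rho_*,1)$. There are $c,C>0$ such that, for large $N$ and $C\log N/\sqrt N\le t\le c$, statements (a) and (b) hold with probability at least $1-e^{-cNt^2}$.

**(a)** All iterates are well defined, and
$$\sup_{k}\ \max_j\ \mathrm{Err}_{jk}\le Ct.$$

**(b)** The iterates converge to limits $z_{j\infty}$, and $\|z_{jk}-z_{j\infty}\|\le C\rho^k$ for all $k$. The limit is an exact fixed point of the algorithm, with $\gamma_1=\gamma_1^*$ in the scheduled version.

**(c)** Moreover, almost surely,
$$\lim_{N\to\infty}\ \sup_k\ \max_j|O_j(z_{jk})-M_j(\theta_{jk})|=0.$$

In particular, the limits $N\to\infty$ and $k\to\infty$ commute. The smallest error in (a) is optimal up to the logarithm, since already $\langle p_{20}\rangle$ fluctuates at order $N^{-1/2}$.

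**Proposition 3 (sharpness).** Assume (A1)–(A3). Consider ordinary VAMP with $\theta_{20}=\theta_2^*$, where $(\theta_1^*,\theta_2^*)$ is an admissible SE fixed point.

1. If $\mathrm{spr}(J)>1$, then (c) fails for some initialization satisfying (A1).
2. If $r_{20}-x=\sqrt{\tau_2^*}\,\mathbf 1$, then (b) fails for every $\rho<\min(1,\sqrt\chi)$.

We do not treat the boundary case $\mathrm{spr}(J)=1$. Nor do we decide whether (a) can survive without (b) when $\chi\ge1$.

### The Bayes-optimal case

Suppose that $X$ is nonconstant with all moments finite, and that $g_1(r,\gamma)$ is the posterior mean of $X$ given $X+\mathcal N(0,1/\gamma)=r$. Suppose that $\mathbb P(S\ne0)>0$ and that $\Xi\sim\mathcal N(0,1/\gamma_w)$ is independent of $S$. Start from $r_{20}=(\mathbb EX)\mathbf 1$ with $\gamma_{20}\to1/\mathrm{Var}X$.

Assumptions (A2) and (A3) hold for every bounded prior, because $\partial_r$ and $\partial_\gamma$ insert $\gamma X$ and $rX-X^2/2$ into posterior cumulants. They also hold for the Bernoulli–Gaussian prior of [1], where $g_1=ar/(1+be^{-cr^2})$ with $a,b,c$ smooth positive functions of $\gamma$.

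**Theorem 4.** In the Bayes-optimal case, assume (A1)–(A3).

**(a)** The SE converges to an admissible fixed point with $\chi\le1$. For fixed laws of $X$ and $S$, we have $\chi<1$ for Lebesgue-almost every $\gamma_w$.

**(b)** The eigenvalues of $D\Phi(\theta_1^*)$ are $\chi$ and
$$\lambda=\chi-\frac{\sigma_2^2\,\tau_1^*\,\mathbb E\psi_1'''}{2(1-\bar\alpha_1)^2},\qquad\text{and}\qquad\lambda\le\frac{1+\chi}2.$$
Hence, when $\chi<1$, Theorem 2 applies to scheduled VAMP with $\rho_*=\sqrt\chi$. It applies to ordinary VAMP if also $\lambda>-1$.

**(c)** Let $X=3\,\mathrm{Bernoulli}(\nu)$, $S=\mathrm{Bernoulli}(18\nu)$ and $\gamma_w=1/(9\nu)$, with $\nu$ small. The SE has a unique fixed point on the matched curve $\tau\gamma=1$, and $\chi=O(\nu)$. However, $\lambda=-9/4+O(\nu)$, and Theorem 2(c) fails for ordinary VAMP for some sequence $\gamma_{20}\to1/\mathrm{Var}X$.

## 3. Exploring a Haar matrix

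We first record consequences of (A2). Locally uniformly in $\gamma$, the functions $\psi_j$ and $\psi_j'$ are Lipschitz in $p$, and Lipschitz in $\gamma$ with constant $C(1+|p|+|w|)$. Also $|\psi_j|\le C(1+|p|+|w|)$. Cauchy–Schwarz and (A1) then give the following *Lipschitz bounds*, uniformly in $N$.

- $O_j$ is Lipschitz where $\|p\|$ is bounded and $\gamma$ lies in a compact subset of $(0,\infty)$.
- $H_j$ is Lipschitz where, in addition, $\alpha$ lies in a compact subset of $(0,1)$.
- On compact admissible sets, $\varphi_j^N$ and $M_j^N$ are Lipschitz and converge uniformly to $\varphi_j$ and $M_j$.

Under (A3), $\varphi_j^N\to\varphi_j$ in $C^1$ on such sets. Indeed, the derivatives are built from expectations of continuous functions of at most quadratic growth.

An *exploration* is a finite sequence of queries $a\mapsto V_ja$. Each side $j$ and vector $a$ may depend measurably on earlier answers. We maintain subspaces $G_j\subset E_j$, initially zero.

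If the queried vector lies in $E_j$, nothing changes. Otherwise, let $u$ be its normalized component orthogonal to $E_j$. Add $u$ to $E_j$, and add the *answer direction* $V_ju$ to both $E_{j'}$ and $G_{j'}$. At all times,
$$E_{j'}=V_jE_j,\qquad E_j=G_j\oplus V_{j'}G_{j'}\quad\text{(orthogonal sum)}.\tag{2}$$
Writing $\Pi$ for orthogonal projection, we get
$$\Pi_{G_{j'}}V_ja=V_j(a-\Pi_{G_j}a)\qquad(a\in E_j).\tag{3}$$
Once $a\in E_j$, later queries do not change $\Pi_{G_j}a$. So we may take $G_j$ to be the final subspace.

A *test family* is a function $h(y,w;\vartheta)$, with $y\in\mathbb R^2$ and $\vartheta$ in a compact subset of $\mathbb R^2$, such that
$$|h(y,w;\vartheta)-h(\tilde y,w;\tilde\vartheta)|\le C\Omega|y-\tilde y|+C\Omega^2|\vartheta-\tilde\vartheta|,\qquad\Omega=1+|w|+|y|+|\tilde y|.$$
Fix a finite list of test families on each side. Call $G_j$ *$t$-Gaussian* if
$$\big|\langle h((a,b),w_j;\vartheta)\rangle-\mathbb E^Nh((Z,Z'),W_j;\vartheta)\big|\le t$$
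for all listed $h$, all $\vartheta$, and all orthonormal $a,b\in G_j$. Here $Z,Z'$ are independent standard normals, independent of $W_j$. If $\dim G_j=1$, here and below we omit $b$ and use the functions that do not depend on it.

**Lemma 5.** Consider an exploration with at most $q=O(\log N)$ queries. For $C\log N/\sqrt N\le t\le c$, both $G_j$ are $t$-Gaussian with probability at least $1-e^{-cNt^2}$.

*Proof.* Given the past, $V_j$ restricts to a Haar isometry from $E_j^\perp$ onto $E_{j'}^\perp$ [1, Lemma 4]. Each new answer direction is therefore uniform on the unit sphere of the current $E_{j'}^\perp$. We may realize the answer direction at step $l$ as
$$e_l=\frac{Z_l-\Pi_lZ_l}{\|Z_l-\Pi_lZ_l\|},$$
where $Z_1,\dots,Z_q$ are independent standard Gaussian vectors and $\Pi_l$ projects onto the current $E_{j'}$.

Each $\Pi_l$ is determined by the past and has rank at most $q$. So $N\sum_l\|\Pi_lZ_l\|^2$ is stochastically dominated by a chi-square variable with $q^2$ degrees of freedom. Since $Nt^2$ exceeds a large multiple of $q^2$, with probability $1-e^{-cNt^2}$ we have
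$$\sum_l\|\Pi_lZ_l\|^2\le t^2,\qquad\max_l\big|\|Z_l\|-1\big|\le t,\qquad\Big\|\sum_lu_lZ_l\Big\|\le2|u|\quad(u\in\mathbb R^q).$$
The answer directions on one side are orthonormal, and
$$Z_l-e_l=(\|Z_l-\Pi_lZ_l\|-1)e_l+\Pi_lZ_l.$$
Hence $\|\sum_lu_l(Z_l-e_l)\|\le3t|u|$ when the sum runs over one side. Every orthonormal pair in $G_j$ is thus within $Ct$ of a pair $(\sum u_lZ_l,\sum\tilde u_lZ_l)$ with $u,\tilde u$ orthonormal in $\mathbb R^q$. This replacement changes $\langle h\rangle$ by at most $Ct$.

Fix $u,\tilde u,\vartheta$. The rows $Y_i$ of the latter pair are independent $\mathcal N(0,I_2)$ vectors. The variable $h(Y_i,w_{j,i};\vartheta)-h(0,w_{j,i};\vartheta)$ can be split into two terms, bounded in absolute value by $C(1+|w_{j,i}|)|Y_i|$ and $C|Y_i|^2$. Apply Hoeffding's inequality to the first and Bernstein's to the second, using $\sum_i|w_{j,i}|^2\le CN$. The average deviates from its mean by more than $t$ with probability at most $4e^{-cNt^2}$.

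On the event above, the average is $C$-Lipschitz in $(u,\tilde u,\vartheta)$, and so is its mean. A $t$-net of these parameters has at most $(C/t)^{2q+2}\le e^{C\log^2N}$ points. A union bound gives accuracy $Ct$ uniformly. Rescaling $t$ finishes the proof. ∎

Call $G_j$ *$\varepsilon$-regular* if, for every orthonormal pair $a,b\in G_j$, the empirical law of $(w_j,a,b)$ is within 2-Wasserstein distance $\varepsilon$ of the law of $(W_j,Z,Z')$. The Wasserstein topology is generated by bounded Lipschitz functions and the second moment. So for each $\varepsilon$ there is a finite list for which $t$-Gaussian implies $\varepsilon$-regular, once $t$ is small and $N$ is large.

### The projected trajectory

Include in the list the families $\psi'$, $\psi^2$, $\psi y_1$, $\psi y_2$ and $F_j(\psi,\sqrt\tau y_1,w)$. Here $\psi=\psi_j(\sqrt\tau y_1,w,\gamma)$, and $\theta=(\tau,\gamma)$ ranges over a compact admissible set.

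Suppose $G_j$ is $t$-Gaussian, $p\in G_j$, and $\theta=(\|p\|^2,\gamma)$ lies in this set. Then $(v,\gamma^+)=H_j(p,\gamma)$ satisfies
$$\|\Pi_{G_j}v\|+\big|(\|v\|^2,\gamma^+)-\varphi_j^N(\theta)\big|+\big|O_j(p,\gamma)-M_j^N(\theta)\big|\le Ct.\tag{4}$$
To see this, write $p=\sqrt\tau a$. Stein's identity $\mathbb E^N[\psi Z]=\sqrt\tau\,\mathbb E^N\psi'$ gives $\langle\psi-\alpha p,a\rangle=O(t)$. For unit $b\in G_j$ orthogonal to $a$, we have $\langle\psi-\alpha p,b\rangle=\langle\psi,b\rangle=O(t)$. This bounds the first term. The other two follow directly from the listed averages.

Define the *projected trajectory* $\tilde z_{jk}=(\tilde p_{jk},\tilde\gamma_{jk})$ as follows. The first query is $V^{\mathsf T}(r_{20}-x)$, and $\tilde z_{20}=z_{20}$. From a state on side $j$, compute $(v,\gamma^+)$ by $H_j$, query $V_jv$, and move to $(\Pi_{G_{j'}}V_jv,\gamma^+)$. In the scheduled version, use the scheduled precision where it applies.

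Then $\tilde p_{jk}\in G_j$ for all $j,k$. Put $\tilde\theta_{jk}=(\|\tilde p_{jk}\|^2,\tilde\gamma_{jk})$. While these points stay in the compact admissible set, (3) and (4) give:

> **(P)** Each projected half-step is within $Ct$ of the exact half-step from the same state. The points $\tilde\theta_{jk}$ follow the finite-$N$ SE recursion with error at most $Ct$ per half-step.

All explorations below stop if a step has $\alpha\notin(0,1)$. The inductions show that this does not happen on the good event.

**Proof of Theorem 1.** The condition $\Lambda^{k+1}t\le c$ forces $k\le\log N$. Apply Lemma 5 to the projected trajectory up to that time, with compact admissible neighborhoods of the $\mathcal K_j$. Let $d$ be the current value of $\|z_{jk}-\tilde z_{jk}\|+|\tilde\theta_{jk}-\theta^N_{jk}|$. Initially $d=0$. By (P) and the Lipschitz bounds, a half-step replaces $d$ by at most $C(d+t)$, as long as $d$ is below a small constant. By (4), $\mathrm{Err}_{jk}\le C(d+t)$. Induction proves the theorem. ∎

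## 4. Contraction on explored vectors

Assume the hypotheses of Theorem 2. In this section $f_j$, $\sigma_j$ and $D\varphi_j$ are taken at $\theta_j^*$.

Fix an exploration. An *$\varepsilon$-frame* is a pair of vectors $p_1^*\in G_1$, $p_2^*\in G_2$ such that both $G_j$ are $\varepsilon$-regular and, with $v_j^*:=V_{j'}p_{j'}^*$,
$$\big|\|p_j^*\|^2-\tau_j^*\big|\le\varepsilon,\qquad\|v_j^*-f_j(p_j^*,w_j)\|\le\varepsilon\qquad(j=1,2).$$
By (2), $v_j^*\perp G_j$. Put $G_j^0=G_j\cap(p_j^*)^\perp$. For a vector $a$ on side $j$, define four coordinates:
$$[a]_1=\|\Pi_{G_j^0}a\|,\quad[a]_2=2\langle a,p_j^*\rangle,\quad[a]_3=2\langle a,v_j^*\rangle,\quad[a]_4=\mathrm{dist}(a,\,G_j+\mathbb Rv_j^*).$$
By (2),
$$E_j=G_j^0\oplus\mathbb Rp_j^*\oplus\mathbb Rv_j^*\oplus V_{j'}G_{j'}^0,$$
and $V_j$ maps these summands onto those of $E_{j'}$ in reverse order. Hence
$$[V_ja]_i=[a]_{5-i}\qquad(a\in E_j).\tag{5}$$
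The next lemma shows that the nonlinear half-step reverses the order again, up to triangular terms.

**Lemma 6.** Consider a sequence of $\varepsilon$-frames with $N\to\infty$ and $\varepsilon\to0$. Let $z,\hat z$ be states at distance $o(1)$ from $(p_j^*,\gamma_j^*)$. Put $(\delta,\eta)=\hat z-z$ and $(\delta^+,\eta^+)=H_j(\hat z)-H_j(z)$. Up to additive errors $o(\|\hat z-z\|)$,
$$[\delta^+]_1\le\sigma_j[\delta]_4,\tag{6}$$
$$[\delta^+]_2=\sigma_j^2\,(\tau_j^*/\tau_{j'}^*)\,[\delta]_3+O([\delta]_4),\tag{7}$$
$$([\delta^+]_3,\eta^+)=D\varphi_j\cdot([\delta]_2,\eta)+O(|[\delta]_3|+[\delta]_4),\tag{8}$$
$$[\delta^+]_4\le\sigma_j[\delta]_1+O(|[\delta]_2|+|\eta|+|[\delta]_3|+[\delta]_4).\tag{9}$$
The constants in $O(\cdot)$ depend only on the limiting model.

*Proof.* Drop the index $j$. Write $\tau=\tau_j^*$ and $\kappa=\tau_{j'}^*=\mathbb Ef^2$. Divide all differences by $\|\hat z-z\|$, so that the permitted errors are $o(1)$. Regard $f=(\psi-\alpha p)/(1-\alpha)$ as a function of $(p,w,\gamma,\alpha)$. At the fixed point,
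$$\mathbb Ef'=0,\qquad f''=\frac{\psi''}{1-\bar\alpha},\qquad f_\gamma=\frac{\psi_\gamma}{1-\bar\alpha},\qquad f_\alpha=\frac{f-p}{1-\bar\alpha}.$$
Functions used as vectors are evaluated at $(p^*,w)$ and the fixed-point parameters.

*Consequences of regularity.* Uniformly over unit $\zeta\in G^0$, the empirical law of $(w,p^*,\zeta)$ converges in Wasserstein distance to that of the independent triple $(W,P,Z)$. Let $u(p,w)$ be continuous with at most linear growth. Then $\|\Pi_{G^0}u\|=o(1)$, and decomposing $\delta$ orthogonally gives
$$\langle\delta,u\rangle=\frac{\mathbb E[uP]}{2\tau}[\delta]_2+\frac{\mathbb E[uf]}{2\kappa}[\delta]_3+O([\delta]_4)+o(1).\tag{10}$$
Also $\|f'\zeta\|=\sigma+o(1)$, while $\langle f'\zeta,p^*\rangle$ and $\langle f'\zeta,v^*\rangle$ are $o(1)$. Since $\mathbb Ef'=0$, we have $\langle f'\zeta,\zeta\rangle=o(1)$. By polarization, $\|\Pi_{G^0}(f'\zeta)\|=o(1)$. Therefore
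$$|\langle\delta,f'\zeta\rangle|\le\sigma[\delta]_4+o(1).\tag{11}$$

*Linearization.* Let $\Delta\alpha$ be the difference of the two empirical divergences. Integrate along the segment from $(p,\gamma,\alpha)$ to $(\hat p,\hat\gamma,\hat\alpha)$. The derivatives involved are continuous with at most linear growth. By Wasserstein convergence, they differ by $o(1)$ in norm from their values at $p^*$, uniformly along the segment. Thus
$$\Delta\alpha=\langle\delta,\psi''\rangle+\eta\,\mathbb E\psi'_\gamma+o(1),\qquad\delta^+=\mu\delta+\eta f_\gamma+\Delta\alpha\,f_\alpha+o(1).\tag{12}$$
Here the vector $\mu$, the average of $f'$ along the segment, has bounded entries and satisfies $\|\mu-f'\|=o(1)$. The unit vectors of $G$, and $v^*$, are asymptotically uniformly square integrable. So $\|(\mu-f')a\|=o(1)$ uniformly over these vectors $a$, and we may replace $\mu$ by $f'$ whenever it multiplies one of them.

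*Proof of (6).* For unit $\zeta\in G^0$, (12) gives $\langle\delta^+,\zeta\rangle=\langle\delta,f'\zeta\rangle+o(1)$. Apply (11).

*Proof of (7).* By Stein's lemma,
$$\mathbb E[Pf_\gamma]=\frac{\tau\,\mathbb E\psi_\gamma'}{1-\bar\alpha},\qquad\mathbb E[Pf_\alpha]=-\frac{\tau}{1-\bar\alpha}.$$
When (12) is paired with $p^*$, the terms in $\eta$ cancel, leaving
$$\langle\delta^+,p^*\rangle=\langle\delta,u\rangle+o(1),\qquad u=pf'-\tau f''.$$
Stein's lemma again gives $\mathbb E[uP]=\tau\mathbb Ef'=0$ and $\mathbb E[uf]=\tau\sigma^2$. Apply (10).

*Proof of (8).* Use the identity $\partial_\tau\mathbb Eh(P)=\mathbb E[Ph'(P)]/(2\tau)$. By (10) and (12),
$$\Delta\alpha=D\bar\alpha\cdot([\delta]_2,\eta)+O(|[\delta]_3|+[\delta]_4)+o(1).\tag{13}$$
The chain rule then gives the claim for $\eta^+$. Next,
$$[\delta^+]_3=\langle\delta,2ff'\rangle+2\eta\,\mathbb E[ff_\gamma]+2\Delta\alpha\,\mathbb E[ff_\alpha]+o(1).$$
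By (10), the first term is $[\delta]_2\,\mathbb E[P(f^2)']/(2\tau)$, up to the errors allowed in (8). Together with (13), the right side is the chain rule for $\mathbb Ef^2$ in the direction $([\delta]_2,\eta)$.

*Proof of (9).* Put $\delta_0=\Pi_{G^0}\delta$. By (12),
$$[\delta^+]_4\le\|\delta^+\|\le\|f'\delta_0\|+C\big(\|\delta-\delta_0\|+|\eta|+|\Delta\alpha|\big)+o(1).$$
Now use $\|f'\delta_0\|=\sigma[\delta]_1+o(1)$ and (13). ∎

Fix $\rho_*<\rho_1<\rho_2<\rho$, and a norm $|\cdot|_\circ$ on $\mathbb R^2$ in which $J$ has operator norm below $\rho_1$. Let $T$ be one full iteration from side 1 to side 1. In the scheduled version, let $T$ output the precision $\gamma_1^*$. The actual $k$-th iteration is then $T$ plus a constant vector of norm at most $C\rho_1^k$. This vector is zero for ordinary VAMP.

Call a state $z$ *explored* if both matrix products needed to compute $Tz$ have been queried.

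**Proposition 7.** There are $\varepsilon_0,C_1>0$ with the following property for large $N$. Given an $\varepsilon_0$-frame, let $\mathcal B$ be the ball of radius $\varepsilon_0$ about $(p_1^*,\gamma_1^*)$. Then $T$ is defined and Lipschitz on $\mathcal B$, uniformly in $N$. There is a norm with $C_1^{-1}\|\cdot\|\le\|\cdot\|_*\le C_1\|\cdot\|$ such that
$$\|T\hat z-Tz\|_*\le\rho_2\|\hat z-z\|_*\qquad\text{for all explored }z,\hat z\in\mathcal B.$$

*Proof.* As $\varepsilon_0\to0$, the first half-step, followed by $V_1$, maps $\mathcal B$ into an $o(1)$-neighborhood of $(p_2^*,\gamma_2^*)$. Both divergences tend to their fixed-point values. This proves the first assertion and lets us apply Lemma 6 on both sides.

For $(\delta,\eta)=\hat z-z$, set
$$(Y_1,Y_2,Y_3,Y_4)=\big([\delta]_1,\ |([\delta]_2,\eta)|_\circ,\ |[\delta]_3|,\ [\delta]_4\big).$$
Let $Y_i^+$ be the same quantities for $T\hat z-Tz$. In each half-step $\delta^+$ is a difference of queried vectors, so (5) applies to it.

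Use Lemma 6 and (5) twice. The resulting system is triangular, with diagonal factors $\sqrt\chi$, $J$, $\chi$, $\sqrt\chi$. Therefore
$$Y_i^+\le\rho_1Y_i+C\sum_{l>i}Y_l+o(\|\hat z-z\|).$$
Choose $L\ge1$ with $\rho_1+3C/L<\rho_2$, and define $\|(\delta,\eta)\|_*=\sum_iL^iY_i$. This norm is equivalent to $\|\cdot\|$ uniformly in $N$, and
$$\|T\hat z-Tz\|_*\le(\rho_1+3C/L+o(1))\,\|\hat z-z\|_*.$$
If no $\varepsilon_0$ worked, a sequence of counterexamples with $\varepsilon_0\to0$ and $N\to\infty$ would contradict this bound. ∎

## 5. Proof of Theorem 2

Write $z_k=z_{1k}$ and $\tilde z_k=\tilde z_{1k}$.

**Parameters.** Let $\Lambda\ge2$ bound the Lipschitz constant of $T$ on balls $\mathcal B$ as in Proposition 7. On such a ball all vector entries are $O(\sqrt N)$. So (A3) gives a constant $a$ such that $DT$ is $N^a$-Lipschitz on $\mathcal B$. Set
$$m=\lceil B_1\log N\rceil,\qquad L_N=m\Lambda^{2m}N^a,\qquad R=\rho_2^m/L_N,\qquad n=\lceil B_2\log N\rceil.$$
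Choose $B_1$ so that $N\rho_2^m\le\rho^m$. The constant $B_2$ is chosen last, in Step 5. Note that $\Lambda^m$, $\rho^{-m}$ and $1/R$ are bounded by powers of $N$ that do not depend on $B_2$.

**The explorations.** Let $b_0,\dots,b_N$ be a fixed orthonormal basis of $\mathbb R^N\times\mathbb R$. For each $i$, exploration $i$ computes:

1. the projected trajectory through iteration $n+1$, and each $T\tilde z_k$;
2. the true trajectory through iteration $n+1$;
3. $m$ iterations of $T$ from $z_n$, and $m$ iterations from $z_n+Rb_i$.

Each exploration makes $O(\log N)$ queries. By Lemma 5 and a union bound, with probability $1-e^{-cNt^2}$ all $N+1$ explorations have $t$-Gaussian subspaces. The list consists of the families for (4), on a neighborhood of the SE trajectory, and those giving the regularity needed in Step 2. The rest of the proof is deterministic on this event. Steps 1–3 use any one exploration.

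**Step 1: the scalar recursions.** By $C^1$ convergence, a full step of the finite-$N$ SE contracts $|\cdot|_\circ$ by the factor $\rho_1$ on a fixed ball about $\theta_1^*$. From some fixed time on, $\theta_{1k}$ lies in the concentric ball of half the radius. Use the Lipschitz bounds before that time and contraction afterwards. With (P), induction gives
$$\sup_k|\theta^N_{jk}-\theta_{jk}|\to0,\qquad|\theta^N_{j,k+1}-\theta^N_{jk}|\le C\rho_2^k,\qquad\max_{k\le n+1}|\tilde\theta_{jk}-\theta^N_{jk}|\le Ct.\tag{14}$$
In particular, (4) and (P) hold along the whole projected trajectory.

**Step 2: finding a frame.** We use Bolthausen's two-time argument [17]. Let $P,\hat P$ be centered and jointly Gaussian with variance $\tau_j^*$ and correlation $u$, independent of $W_j$. The Hermite expansion gives
$$\mathbb E[f_j(P,W_j)f_j(\hat P,W_j)]=\sum_{l\ge0}a_lu^l,\qquad a_l\ge0,\quad\sum_la_l=\tau_{j'}^*,\quad\sum_lla_l=\tau_j^*\sigma_j^2.\tag{15}$$
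Since $1-u^l\le l(1-u)$ on $[-1,1]$,
$$\mathbb E\big(f_j(P,W_j)-f_j(\hat P,W_j)\big)^2\le\sigma_j^2\,\mathbb E(P-\hat P)^2.$$

In this step, $o(1)$ refers to the joint limit $k,N\to\infty$ and $t,\varepsilon\to0$, where $\varepsilon$ is the regularity level. By (14), $\tilde\theta_{jk}=\theta_j^*+o(1)$. So the vector output of $H_j(\tilde z_{jk})$ is $f_j(\tilde p_{jk},w_j)+o(1)$.

Consecutive projected iterates on side $j$ lie in $G_j$, so regularity transfers the last inequality to them. With (P), the bounded sequence $D_k=\|\tilde p_{1,k+1}-\tilde p_{1k}\|^2$ satisfies
$$D_{k+1}\le\chi D_k+o(1).$$
As $\chi<1$, this gives $D_k=o(1)$. Consequently,
$$V\tilde p_{2k}=f_1(\tilde p_{1k},w_1)+o(1),\qquad V^{\mathsf T}\tilde p_{1k}=V^{\mathsf T}\tilde p_{1,k+1}+o(1)=f_2(\tilde p_{2k},w_2)+o(1).$$

Given a small $\varepsilon_1\le\varepsilon_0$, we can therefore fix a large $K$ and a small $\varepsilon$ such that, for small $t$ and large $N$:

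- $(\tilde p_{1K},\tilde p_{2K})$ is an $\varepsilon_1$-frame;
- $\|\tilde z_{K+1}-\tilde z_K\|$, $|\tilde\gamma_{1K}-\gamma_1^*|$ and $\rho_1^K$ are at most $\varepsilon_1$.

The proof of Theorem 1 gives $\|z_k-\tilde z_k\|\le C_Kt$ for $k\le K+1$. Decrease $c$ so that $C_Kt\le\varepsilon_1$. The frame, and hence the ball $\mathcal B$, is the same in all the explorations.

**Step 3: iterations up to $n$.** Put $\Delta_k=\|z_{k+1}-z_k\|_*$. While the iterates remain in $\mathcal B$, Proposition 7 gives $\Delta_{k+1}\le\rho_2\Delta_k+C\rho_1^k$. Hence
$$\Delta_k\le C\varepsilon_1\rho_2^{k-K}\qquad(K\le k\le n),\tag{16}$$
with $C$ independent of $\varepsilon_1$ and $K$. Fix $\varepsilon_1$ small enough. Summing (16) then shows inductively that $z_k$ stays within $\varepsilon_0/2$ of the center of $\mathcal B$.

Similarly, (P) and Proposition 7 give
$$\|z_{k+1}-\tilde z_{k+1}\|_*\le\rho_2\|z_k-\tilde z_k\|_*+Ct.$$
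By induction, for small $t$, the states $\tilde z_k$ stay in $\mathcal B$ and $\|z_k-\tilde z_k\|\le Ct$. One more half-step gives the same bound on side 2. With (4) and (14), this proves (a) for $k\le n$.

**Step 4: the full Jacobian.** Let $\mathcal U$ be the closed ball of radius $R$ about $z_n$. By (16), $\|Tz_n-z_n\|\le C\rho_2^n$. Put $Q=C'm\Lambda^m\rho_2^n$, with $C'$ a large constant. For large $B_2$ we have $(\Lambda+4)Q\le R$. Also $\Lambda^mR\to0$.

The Lipschitz bound now shows, by induction on $l\le m$, that $T^l\mathcal U\subset\mathcal B$ and
$$\|T^lz_n-z_n\|\le Q/2,\qquad\|z_{k+l}-T^lz_k\|\le Q\rho_2^{k-n}\quad\text{if }k\ge n\text{ and }z_k\in\mathcal U.\tag{17}$$
By the chain rule, $DT^m$ is $L_N$-Lipschitz on $\mathcal U$.

Apply Proposition 7 $m$ times within exploration $i$. The norm $\|\cdot\|_*$ depends on $i$, but $C_1$ does not. Thus
$$\|T^m(z_n+Rb_i)-T^mz_n\|\le C_1^2\rho_2^mR.$$
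For every $z\in\mathcal U$ and every $i$, it follows that
$$\|DT^m(z)b_i\|\le C_1^2\rho_2^m+2L_NR=(C_1^2+2)\rho_2^m.$$
The operator norm is at most the Hilbert–Schmidt norm. So for large $N$,
$$\sup_{z\in\mathcal U}\|DT^m(z)\|_{\rm op}\le(C_1^2+2)\sqrt{N+1}\,\rho_2^m\le\rho^m\le\tfrac12.\tag{18}$$
This bound holds at all points of $\mathcal U$, whether explored or not.

**Step 5: all later iterations.** By (17) and (18), $T^m$ is a contraction of $\mathcal U$ into itself. Its unique fixed point $z_\infty$ satisfies $\|z_\infty-z_n\|\le Q$. The point $Tz_\infty$ is also fixed by $T^m$, and it lies within $(\Lambda+1)Q\le R$ of $z_n$. Hence $Tz_\infty=z_\infty$.

Put $d_l=\|z_{n+lm}-z_\infty\|$. While $z_{n+lm}\in\mathcal U$,
$$d_{l+1}\le\rho^md_l+Q\rho_2^{lm}.$$
Since $d_0\le Q$ and $\rho_2^m\le\rho^m/2$, we get $d_l\le3Q\rho^{(l-1)m}$ for $l\ge1$. In particular $\|z_{n+lm}-z_n\|\le4Q\le R$, so the induction continues for all $l$.

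Using (17) between multiples of $m$, we obtain for every $k\ge n$
$$\|z_k-z_\infty\|\le4\Lambda^mQ\rho^{k-n-2m}=\Big[4C'm\Lambda^{2m}\rho^{-2m}(\rho_2/\rho)^n\Big]\rho^k.$$
Choose $B_2$ large enough for Step 4, and so that the bracket is at most 1 and $\rho^n\le1/N$. Together with (16) and one half-step, this proves (b).

For $k>n$, the state $z_{jk}$ is within $C/N$ of $z_{jn}$. By (14), $\theta^N_{jk}$ is within $C/N$ of $\theta^N_{jn}$. This extends (a) to all $k$.

Finally, take $t=N^{-1/4}$. Borel–Cantelli, (14) and the uniform convergence $M_j^N\to M_j$ give (c). ∎

## 6. Proof of Proposition 3

**(1)** The derivative of $\varphi_1\circ\varphi_2$ at $\theta_2^*$ has the same eigenvalues as $J$. A fixed point of a $C^1$ map whose derivative has spectral radius above one is Lyapunov unstable. So there are points $\theta^{(l)}\to\theta_2^*$ whose orbits first leave a fixed small ball about $\theta_2^*$ at finite times $k_l$.

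For each $l$, Theorem 1 shows that VAMP initialized at $\theta^{(l)}$ tracks this orbit through time $k_l$, with probability tending to one. Let $l=l(N)\to\infty$ sufficiently slowly. Then (A1) holds with $\theta_{20}=\theta_2^*$. However, $\sup_k|(\|p_{2k}\|^2,\gamma_{2k})-\theta_2^*|$ is bounded away from zero with probability tending to one.

**(2)** We may assume $\chi>0$. Let $\mathcal R_j(u)$ be the series in (15) divided by $\tau_{j'}^*$. It is nonconstant, and its coefficients are nonnegative with sum one. So it maps $(-1,1)$ into itself. Also $(\mathcal R_1\circ\mathcal R_2)'(1)=\chi$.

For fixed $k$, regularity and the comparison with the projected trajectory show that $\langle p_{2k},p_{2,k+1}\rangle/\tau_2^*$ converges in probability to $u_k$, where
$$u_0=\mathbb Ef_1/\sqrt{\tau_2^*}\in(-1,1),\qquad u_{k+1}=\mathcal R_1(\mathcal R_2(u_k)).$$
Thus $\|p_{2,k+1}-p_{2k}\|^2\to2\tau_2^*(1-u_k)>0$. If (b) held, then $1-u_k\le C\rho^{2k}$. This would give $u_k\to1$, hence $(1-u_{k+1})/(1-u_k)\to\chi$, and so $\chi\le\rho^2$. ∎

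## 7. Proof of Theorem 4

**Derivatives on the matched curve.** When $\tau\gamma=1$, we have $\mathbb E\psi_j^2=\bar\alpha_j\tau$ and $\bar\alpha_j\in(0,1)$ on both sides. For $j=1$ this follows from $g_1'=\gamma\,\mathrm{Var}(X\mid X+P)$ and comparison with the best affine estimator. For $j=2$ it is a direct computation. By (1), each $\varphi_j$ preserves the curve $\tau\gamma=1$, as observed in [1].

Three facts hold on this curve.

- The partial derivative of the right side of (1) in $\bar\alpha_j$ is $2(\mathbb E\psi_j^2-\bar\alpha_j\tau)/(1-\bar\alpha_j)^3=0$.
- We have $\partial_\gamma\mathbb E\psi_j^2=0$, because the matched $\gamma$ minimizes the mean squared error.
- We have $\partial_\tau\mathbb E\psi_j^2=\mathbb E[(\psi_j')^2+\psi_j\psi_j'']=\mathbb E(\psi_j')^2$. Indeed $\psi_2''=0$, and $\psi_1$ is orthogonal to functions of $X+P$.

Therefore
$$\nabla_{(\tau,\gamma)}\,\mathbb Ef_j^2=(\sigma_j^2,\,0).\tag{19}$$

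Let $e(\tau,\gamma)=\tau-1/\gamma$ measure the deviation from the curve. The function
$$e\circ\varphi_j=\mathbb Ef_j^2-\frac{\bar\alpha_j}{\gamma(1-\bar\alpha_j)}$$
vanishes on the curve, and $\partial_\tau\bar\alpha_j=\frac12\mathbb E\psi_j'''$. So, to first order, $\varphi_j$ multiplies $e$ by
$$\partial_\tau(e\circ\varphi_j)=\sigma_j^2-\frac{\tau\,\mathbb E\psi_j'''}{2(1-\bar\alpha_j)^2}.\tag{20}$$
For $j=2$ this factor is $\sigma_2^2$.

**Proof of (a).** Let $\Psi$ be the map $\tau_{2k}\mapsto\tau_{2,k+1}$ along the curve. By (19), $\Psi'=\sigma_1^2\sigma_2^2\ge0$. Write $\mathrm{mmse}(\gamma)=\mathbb E\psi_1^2$. In terms of precisions, the two half-steps are
$$\omega(\gamma)=\frac1{\mathrm{mmse}(\gamma)}-\gamma,\qquad\Gamma(\omega,\gamma_w)=\frac1{\mathbb E(\gamma_wS^2+\omega)^{-1}}-\omega.$$
Comparison with the best affine estimator gives $\Psi\le\mathrm{Var}X=\tau_{20}$, with equality only if $g_1(\cdot,\gamma)$ is affine. Jensen's inequality gives $\Gamma\le\gamma_w\mathbb ES^2$. So the SE variances decrease to positive limits, which form an admissible fixed point.

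Suppose $\chi>1$. The fixed point is then repelling, so the sequence must reach it in finitely many steps. But $\Psi(\tau)>\tau_2^*$ for all $\tau>\tau_2^*$, so it must start there. Then $\Psi(\tau_{20})=\mathrm{Var}X$, the denoiser is affine, and $\sigma_1=0$. This contradiction proves $\chi\le1$.

Since $\partial\Gamma/\partial\gamma_w>0$, the solutions of $\gamma=\Gamma(\omega(\gamma),\gamma_w)$ form a $C^1$ graph $\gamma_w=h(\gamma)$ over an open set. Along it, $h'=(1-\chi)/\partial_{\gamma_w}\Gamma$. Thus $\chi=1$ occurs only at critical values of $h$. These have measure zero by Sard's theorem.

**Proof of (b).** The curve is invariant, so the eigenvalues are the multipliers along it and across it. By (19) and (20), they are $\chi$ and $\lambda$. For scheduled VAMP, (19) gives $J=\mathrm{diag}(\chi,0)$. When $\chi<1$, the schedule converges at rate at most $\chi$. Hence $\rho_*=\sqrt\chi$.

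It remains to bound $\lambda$. Write $\alpha=\bar\alpha_1$ and $\tau=\tau_1^*$, and let $\pi$ be the density of $X+P$. Tweedie's formula gives $g_1'=1+\tau(\log\pi)''$. Hence $\tau\pi''/\pi\ge g_1'-1$. Since $g_1'\ge0$, two integrations by parts give
$$\tau\,\mathbb E\psi_1'''=\tau\int g_1'\pi''\ \ge\ \mathbb E[g_1'(g_1'-1)]=(1-\alpha)^2\sigma_1^2-\alpha(1-\alpha).$$
Therefore
$$\lambda\le\frac\chi2+\frac{\sigma_2^2\,\alpha}{2(1-\alpha)}.$$
At a fixed point the two precision updates force $\bar\alpha_2=1-\alpha$. Since $\psi_2'\in[0,1]$, its variance is at most $\alpha(1-\alpha)$. So $\sigma_2^2\le(1-\alpha)/\alpha$, and $\lambda\le(1+\chi)/2$.

**Proof of (c).** Let $b$ be the posterior probability that $X=3$. Then $\mathbb Eb=\nu$. Bounding $b$ by the posterior odds gives
$$\mathbb Eb^2=\nu\,\mathbb E[b\mid X=3]\le\frac{\nu^2e^{9\gamma}}{1-\nu}.$$
Also $g_1'=9\gamma b(1-b)$ and $g_1'''=81\gamma^3b(1-b)(1-6b+6b^2)$. Uniformly for $\gamma\le2$, it follows that
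$$\omega(\gamma)=\gamma_w(1+O(\nu)),\quad\bar\alpha_1=O(\nu),\quad\sigma_1^2=O(\nu^2),\quad\mathbb E\psi_1'''=81\gamma^3\nu(1+O(\nu)).$$
On side 2,
$$\Gamma=\frac{2\omega}{\omega+(1-18\nu)\gamma_w}<2,\qquad\sigma_2^2=\frac{1-18\nu}{18\nu}.$$

Thus every matched fixed point has $\gamma_1=1+O(\nu)$. Since $1/\mathrm{Var}X=\gamma_w(1+O(\nu))$, we also have $\bar\gamma_{1k}=1+O(\nu)$ for all $k\ge1$. In this range the slope along the curve is $O(\nu)$. So the matched fixed point is unique and $\chi=O(\nu)$.

By (20), the transverse multiplier is $-9/4+O(\nu)$ along the whole trajectory. Fix a small $\nu$. By compactness, there is $c>0$ such that
$$|e(\Phi(\theta))|\ge2|e(\theta)|$$
whenever $\theta$ is within $c$ of some $\theta_{1k}$.

Any small nonzero change of $\gamma_{20}$ makes $e\ne0$ at iteration 1, because $\sigma_2^2>0$. The deviation then at least doubles at each iteration, until the perturbed SE is more than $c$ from the unperturbed one. Let the change tend to zero slowly with $N$ and apply Theorem 1, as in the proof of Proposition 3(1). This gives the claimed failure. ∎
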